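\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\st}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[The graph complex in positive degrees]{Loops, wheels and the cohomology of Kontsevich's graph complex in positive degrees}
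\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Graph complexes, weight systems, moduli spaces of curves}

\begin{abstract}
We prove that the cohomology of Kontsevich's graph complex $\GC_2$ is infinite dimensional in every degree $k\geq 7$ congruent to $2$ or $3$ modulo $4$. The classes are brackets of one or two loop classes with a generator of the Grothendieck-Teichm\"uller Lie algebra, and we determine exactly which of these brackets vanish. Infinitely many of them are trivalent. As an application we prove the conjecture of Payne and Willwacher that $\dim H_c^{2g+k}(\mM_g)$ grows at least exponentially in $g$ for all but finitely many $k\geq 0$.
\end{abstract}
\maketitle

\section{Introduction}
The graph complex $\GC_2$ is a differential graded Lie algebra introduced by M. Kontsevich \cite{K1,K2}. Its cohomology controls the deformations of the little disks operad \cite{W}, gives the top weight cohomology of the moduli spaces of curves \cite{CGP}, and produces characteristic classes of disk bundles \cite{K1,Wat1}. We write $H^k(\GC_2)_g$ for the part of degree $k$ and loop order $g$. It vanishes for $k>g-3$, because the graphs of degree $g-3$ are already trivalent.

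T. Willwacher \cite{W} proved that $H^{<0}(\GC_2)=0$ and that $H^0(\GC_2)$ is the Grothendieck-Teichm\"uller Lie algebra $\grt_1$. For each odd $a\geq 3$ this gives a class $\sigma_a\in H^0(\GC_2)_a$ whose representatives contain the wheel with $a$ spokes. These classes generate a free Lie algebra \cite{Br1}, and by the recent proof of the Deligne-Drinfeld conjecture \cite{OAI,WDD} they generate all of $H^0(\GC_2)$.

Much less is known in positive degrees. Computer calculations reach loop order $11$, and somewhat further in a few degrees \cite{BW,W11}. The Euler characteristic shows that the cohomology is very large \cite{Bor}, but does not locate it. The spectral sequence of Khoroshkin, Willwacher and \v Zivkovi\'c \cite{KWZ} yields lower bounds, see also \cite{Wtri}, and $H^3(\GC_2)$ is known to grow at least exponentially, see \cite[Section 1]{PW}. To our knowledge, $0$ and $3$ were the only degrees in which the cohomology was known to be infinite dimensional. Our main result treats half of all degrees.

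\begin{thm}\label{thm:main}
Let $k=3$, or let $k\geq 7$ be congruent to $2$ or $3$ modulo $4$. Then
\[
H^k(\GC_2)_g\neq 0\qquad\text{for } g=k+3,\ k+5,\ k+7,\ \dots
\]
In particular $H^k(\GC_2)$ is infinite dimensional, and the trivalent cohomology $H^{g-3}(\GC_2)_g$ is nonzero for every $g\geq 10$ congruent to $1$ or $2$ modulo $4$.
\end{thm}

The statement would be false for $k=2$ and $k=6$, since $H^2(\GC_2)_5=H^6(\GC_2)_9=0$ \cite{BW}.

To describe the classes, let $L_n$ be the $n$-gon. For odd $a\geq3$ the graph $L_{2a-1}$ is a cocycle in the larger complex in which bivalent vertices are allowed. The bracket with it acts on $H(\GC_2)$, raising the degree by $2a-3$ and the loop order by one. Up to sign it replaces a vertex by a $(2a-1)$-gon, each corner of which receives at least one edge. Our second result says that these operations kill $\sigma_c$ only when the bound $k\leq g-3$ forces them to.

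\begin{thm}\label{thm:brackets}
Let $a,b,c\geq 3$ be odd, and let $\sigma_c\in H^0(\GC_2)_c$ be any class with nonzero wheel coefficient.
\begin{enumerate}
\item The class $[L_{2a-1},\sigma_c]\in H^{2a-3}(\GC_2)_{c+1}$ is nonzero if and only if $c\geq 2a-1$.
\item For $a<b$, the class $[L_{2a-1},[L_{2b-1},\sigma_c]]\in H^{2a+2b-6}(\GC_2)_{c+2}$ is nonzero if and only if $c\geq 2a+2b-5$.
\end{enumerate}
\end{thm}

S. Payne and T. Willwacher \cite[Corollary 1.2]{PW} showed that $\dim H_c^{2g+k}(\mM_g;\Q)$ grows at least exponentially in $g$ for $0\leq k\leq 53$, $k\notin\{1,4,7,20,51\}$. They conjectured the same for all but finitely many $k\geq0$ \cite[Conjecture 1.3]{PW}. Theorem \ref{thm:main} supplies the input that their method needs.

\begin{cor}\label{cor:Mg}
For every $k\geq 0$ with $k\notin\{1,4,7,20\}$, the dimension of $H_c^{2g+k}(\mM_g;\Q)$, or equivalently of $H^{4g-6-k}(\mM_g;\Q)$, grows at least exponentially in $g$.
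\end{cor}

A second application, to diffeomorphisms of disks, is Corollary \ref{cor:disks}.

\begin{rem}
The proof uses the deformed differential of \cite{KWZ}, for which $[\sigma_a,\sigma_c]$ has a primitive whose leading term is a multiple of $[L_{2a-1},\sigma_c]$. Looking for classes in this way is not new \cite{KWZ,Wtri}. The difficulty is to show that the leading term cannot be removed. We do this by finding an invariant of the primitive that obeys a first order differential equation, which we solve.

The invariant combines two known devices. One is the marking of a vertex, as in \cite{W}. The other is a weight system in the sense of \cite{K1,BN}, built from the odd trace on the matrix superalgebra $Q(n)$. This trace was applied to ribbon graph complexes by S. Barannikov \cite{Bar}. We need a formal version in which the trace of the identity does not vanish.
\end{rem}

\begin{rem}
Our classes have the numbers of edges that F. Brown's conjecture \cite[Conjecture 2.5]{Br2} assigns to products of two or three canonical forms, but we do not compare them with his integrals. We prove nothing about positive degrees congruent to $0$ or $1$ modulo $4$. In particular the conjecture $H^1(\GC_2)=0$ is not addressed.
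\end{rem}

\subsection{Structure of the paper}
Section \ref{sec:notation} lists our conventions and the results we quote. In Section \ref{sec:hub} we map the graph complex to a space of trivalent diagrams, and in Section \ref{sec:weight} we construct the weight system on that space. The two theorems are proved in Section \ref{sec:proof} and applied in Section \ref{sec:app}. Two calculations are deferred to the appendices. The proofs of the theorems use neither computer calculations nor the freeness of $\grt_1$.

\section{Notation and Conventions}\label{sec:notation}
The ground field $\K$ has characteristic zero. We write $[m]F$ for the coefficient of a monomial $m$ in a series $F$.

Graphs are finite, have no tadpoles, and come with an ordering of their edges. Isomorphic graphs are identified, and reordering the edges multiplies a graph by the sign of the permutation. Hence graphs with multiple edges are zero. All signs below follow one rule: \emph{a new edge is put in the first position, and an edge is moved to the first position before it is deleted or contracted.} The number of edges of $\Gamma$ is $|\Gamma|$. The \emph{degree} of a connected graph of loop order $g$ is $|\Gamma|-2g$.

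Let $\sG$ be spanned by the connected graphs with all vertices at least bivalent, and $\GC_2\subset\sG$ by those with all vertices at least trivalent. We do not complete with respect to the loop order. Let $\Gamma\bullet\Gamma'$ be the sum over all ways of inserting $\Gamma'$ into a vertex of $\Gamma$ and reattaching the loose edges to vertices of $\Gamma'$, with the edges of $\Gamma$ listed first. The Lie bracket is
\[
[\Gamma,\Gamma']=\Gamma\bullet\Gamma'-(-1)^{|\Gamma||\Gamma'|}\,\Gamma'\bullet\Gamma .
\]
It adds degrees and loop orders. The differential $\delta$ sums over all vertices and all unordered partitions of the incident edges into two nonempty sets, and splits the vertex accordingly into two vertices joined by a new edge. The operator $\nabla$ sums over all unordered pairs of distinct vertices and joins them by a new edge. Thus $\delta$ has degree $1$ and preserves the loop order, while $\nabla$ has degree $-1$ and raises the loop order by one. Both are derivations preserving $\GC_2$, and
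\[
d=\delta+\nabla
\]
squares to zero \cite{KWZ}. When using $d$ we grade by the number of edges, so that each graded piece is finite dimensional. We denote by $\mF^p$ the span of the graphs of loop order at least $p$.

\begin{thm}\label{thm:known}
The following statements are known.
\begin{enumerate}
\item \cite[Proposition 3.4]{W} The complex $(\sG,\delta)$ is the direct sum of $\GC_2$ and the span of the graphs having a bivalent vertex. The second summand is acyclic in loop orders $\geq2$. In loop order $1$ it is spanned by $L_5,L_9,L_{13},\dots$
\item \cite[Theorem 1.1, Proposition 9.1]{W} One has $H^{<0}(\GC_2)=0$. For odd $a\geq 3$ there is a class $\sigma_a\in H^0(\GC_2)_a$ with nonzero coefficient of the wheel with $a$ spokes.
\item \cite{CGV}, \cite[Appendix F]{W} Every class in $H(\GC_2)$ is represented by graphs without cut vertices.
\item \cite[Section 3]{KWZ} The complex $(\sG,d)$ is acyclic.
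\end{enumerate}
\end{thm}

The wheel coefficient does not depend on the representative, because every edge of a wheel lies in a triangle.

\section{Diagrams with a hub}\label{sec:hub}
\subsection{The space of diagrams}
A \emph{diagram} is a graph, not necessarily connected, with one distinguished vertex, the \emph{hub}, such that all other vertices are trivalent. The edges at the hub are called \emph{hairs}. Let $\mB$ be the span of the diagrams modulo the IHX relations: if a graph fails to be a diagram only because one vertex other than the hub is $4$-valent, then the three splittings of that vertex into two trivalent vertices sum to zero. We need three operations on diagrams.
\begin{itemize}
\item For distinct hairs $e,f$, the diagram $s_{ef}\Gamma$ is obtained by moving $e$ and $f$ from the hub to a new vertex, and joining that vertex to the hub by a new edge.
\item $Y\Gamma$ is the sum over all ways of moving a set of three hairs from the hub to a new vertex. No edge is added.
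\item $\Gamma*\Gamma'$ is a sum over the hairs $e$ of $\Gamma$ and $f$ of $\Gamma'$. One identifies the hubs, listing the edges of $\Gamma$ first, deletes $f$, and moves $e$ from the hub to the other endpoint of $f$.
\end{itemize}
The operations $Y$ and $*$ descend to $\mB$. Keeping $f$ and deleting $e$ gives the same graph with the opposite sign, so
\begin{equation}\label{equ:antisym}
\Gamma'*\Gamma=-(-1)^{|\Gamma||\Gamma'|}\,\Gamma*\Gamma'.
\end{equation}
The next lemma is the usual invariance property of Jacobi diagrams (cf.\ \cite{BN}), with our signs.

\begin{lemma}\label{lem:gauge}
Let $\Gamma$ be a diagram, possibly with multiple edges, and let $e$ be a hair. Then $\sum_{f\neq e}s_{ef}\Gamma=0$ in $\mB$, where $f$ runs over the other hairs.
\end{lemma}
\begin{proof}
Let $i$ be a half-edge at a vertex $w$ other than the hub, belonging to an edge $f\neq e$. Subdivide $f$, regard the segment at $w$ as the new edge, and move $e$ from the hub to the subdivision point. Call the result $\Gamma_i$. If $w$ is an endpoint of $e$, then $\Gamma_i$ has a double edge and vanishes. Otherwise the sum of the three $\Gamma_i$ at $w$ is an IHX relation. Hence $\sum_i\Gamma_i=0$. If $f$ is not a hair, the terms for its two half-edges differ by a transposition of edges and cancel. If $f$ is a hair, its only term is $-s_{ef}\Gamma$.
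\end{proof}

\subsection{Three maps from graphs to diagrams}
We define linear maps $J,J',J''\colon\sG\to\mB$ on a graph $\Gamma$ without multiple edges as follows.
\begin{itemize}
\item $J\Gamma$ sums over the vertices $v$ such that all other vertices are trivalent. One declares $v$ to be the hub.
\item $J'\Gamma$ sums over the ordered pairs $(v,w)$ of adjacent vertices such that $w$ is $4$-valent and all vertices other than $v,w$ are trivalent. One deletes the edge $vw$ and declares $v$ to be the hub.
\item $J''\Gamma$ sums over the ordered pairs $(v,w)$ of adjacent vertices such that all other vertices are trivalent. One contracts the edge $vw$ to form the hub, and multiplies by $(-1)^{\mathrm{val}(w)-1}$.
\end{itemize}
Suppose $\Gamma$ has degree $k$ and loop order $g$, and a term of $J\Gamma$ has $h$ hairs and $n$ vertices besides the hub. Then $2|\Gamma|=3n+h$ and $g=|\Gamma|-n$, whence
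\begin{equation}\label{equ:count}
h=g-k,\qquad n-h=2k.
\end{equation}
So $J$ vanishes in negative degrees, and in degree $0$ its terms are unions of wheels with a common hub.

\begin{prop}\label{prop:J}
Let $X,X'\in\GC_2$, with $X$ of degree $k$ and loop order $g$. Then:
\begin{enumerate}
\item $J\delta X=0$;
\item $J'\delta X=YJX$, modulo diagrams without hairs;
\item $J'\nabla X=2k\,JX$;
\item $J'[X,X']=2\,JX*JX'$;
\item $J''\delta X=-\bigl(1+(-1)^{g-k}\bigr)JX$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $X$ and $X'$ are graphs. In $\delta X$ we keep all terms of the definition, including those with a bivalent vertex, although these cancel. The endpoints of the new edge are called the new vertices.

(1) If the hub is not new, a $4$-valent vertex has been split, and these terms form IHX relations. If the hub is new, the other new vertex is trivalent. These terms are $\sum_{\{e,f\}}s_{ef}\Gamma$, for $\Gamma$ a term of $JX$, and they vanish by Lemma \ref{lem:gauge}.

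(2) There are four cases for the pair $(v,w)$. If neither vertex is new, we get IHX relations. If only $w$ is new, then a $5$-valent vertex has been split, and two of its four edges other than $vw$ went to the other new vertex. After deleting $vw$, the six choices give twice an IHX relation. If only $v$ is new, we get $-\sum_{\{e,f\}}s_{ef}\Gamma=0$, for $\Gamma$ a term of $J'X$. If both are new, the deleted edge is the new edge, and $w$ has taken three of the old edges, but not all of them. This gives the terms of $YJX$ that have a hair.

(3) Both endpoints of the added edge are at least $4$-valent, so they are $v$ and $w$. Hence we get each term of $JX$ once for every vertex $w\neq v$ not adjacent to $v$. There are $2k$ of these by \eqref{equ:count}.

(4) Consider a term of $J'(X\bullet X')$, with $X'$ inserted at the vertex $u$. Before the deletion, all valences are at least $3$, and the sum of $\mathrm{val}-3$ over the vertices other than the hub is $1$. So at most one edge at $u$ is reattached to a vertex other than the hub. In particular the hub lies in $X'$. The terms with exactly one such edge make up $JX*JX'$. The terms with none come from the one-point unions of $X$ and $X'$. These are graded symmetric in $X,X'$ and cancel in the bracket. Now use \eqref{equ:antisym}.

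(5) If neither $v$ nor $w$ is new, we get IHX relations. Suppose exactly one of them is new. Then $vw$ comes from an edge of $X$, whose contraction is a diagram $\Gamma$, possibly with multiple edges. Its hairs fall into the sets $P$ and $Q$ coming from $v$ and $w$. The splitting moves two elements of $P$, or two elements of $Q$, to a trivalent vertex, and in the second case the valence of $w$ drops by one. Up to sign the contribution is therefore
\[
\sum_{\{e,f\}\subset P}s_{ef}\Gamma-\sum_{\{e,f\}\subset Q}s_{ef}\Gamma
=\frac12\Bigl(\sum_{e\in P}-\sum_{e\in Q}\Bigr)\sum_{f\neq e}s_{ef}\Gamma=0 .
\]
If both are new, the contraction undoes the splitting. A term of $JX$ with $h$ hairs then appears with coefficient $\sum_{j=1}^{h-1}(-1)^j\binom hj=-1-(-1)^h$, and $h=g-k$.
\end{proof}

\begin{rem}
Part (5) says that $J$ kills cocycles with $g-k$ even. It is an elementary counterpart of the vanishing of the odd differentials in the spectral sequence of \cite{KWZ}, a phenomenon studied in \cite{Z,Wtri,TZ}.
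\end{rem}

\section{A weight system from the odd trace}\label{sec:weight}
\subsection{Formal odd traces}
Let $\mA$ be the free associative superalgebra on even letters $x,x',\dots$ and odd letters $c_1,c_2,\dots$ Let $\mT$ be the supercommutative algebra generated by symbols $\tau(A)$ of parity $|A|+1$, one for each word $A$, subject to
\[
\tau(AB)=(-1)^{|A||B|}\tau(BA).
\]
The empty word is allowed. Extend $\tau$ to a right $\mT$-linear map $\mT\otimes\mA\to\mT$. For a letter $u$ define an operator $D_u$ of parity $|u|+1$ on $\mT\otimes\mA$ by
\begin{equation}\label{equ:D}
\begin{gathered}
D_u\tau(C)=\sum_{C=AuB}(-1)^{|A||uB|}BA,\qquad
D_uC=2\sum_{C=AuB}(-1)^{(|A|+1)|u|}\tau(A)B,\\
D_u(Fm)=(D_uF)\,m+(-1)^{|F|(|u|+1)}F\,D_um ,
\end{gathered}
\end{equation}
for words $C$, $F\in\mT$ and $m\in\mT\otimes\mA$. For $i\neq j$ let $\pi_{ij}=\tau D_{c_i}D_{c_j}$, an odd operator on $\mT$. It is right linear over elements not involving $c_i,c_j$. If $A$ and $B$ do not involve these letters, then
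\begin{equation}\label{equ:fierz}
\pi_{ij}\bigl(\tau(c_iA)\tau(c_jB)\bigr)=\tau(AB),\qquad
\pi_{ij}\,\tau(c_jAc_iB)=2\,\tau(A)\tau(B).
\end{equation}
The following lemma is proved in Appendix \ref{app:matrix}.

\begin{lemma}\label{lem:commute}
One has $\pi_{ij}=\pi_{ji}$. The operators $\pi_{ij}$ anticommute with each other and commute with the operator $\tau D_x^3$ on $\mT$.
\end{lemma}

The elements $p_n=\tau(x^n)$, $n\geq0$, generate an exterior algebra $\Lambda\subset\mT$. We give $p_n$ \emph{weight} $n$ and abbreviate
\[
D=D_x,\qquad \st{\xi_1,\dots,\xi_n}=\tau(e^{\xi_1x})\cdots\tau(e^{\xi_nx}),\qquad w_a=[\xi^a]\st{\xi,-\xi}.
\]
The series $\st{\xi_1,\dots,\xi_n}$ is antisymmetric in the formal variables $\xi_i$. Let $\mY$ be the even derivation of $\Lambda$ with $\mY p_n=\frac13n(n-1)(n-2)p_{n-3}$, so that
\begin{equation}\label{equ:eigen}
\mY\st{\xi_1,\dots,\xi_n}=\tfrac13(\xi_1^3+\dots+\xi_n^3)\,\st{\xi_1,\dots,\xi_n}.
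\end{equation}
In particular $\mY w_a=0$.

\subsection{The weight of a diagram}
Number the half-edges of a diagram $\Gamma$. To a trivalent vertex with half-edges $i,j,l$, other than the hub, assign $\tau(c_i[c_j,c_l])$, where $[c_j,c_l]=c_jc_l+c_lc_j$. This element is even and symmetric in $i,j,l$. To each half-edge $i$ at the hub assign the even element $\tau(xc_i)$. Let $V_\Gamma$ be the product of all these elements. If $e_1,\dots,e_N$ are the edges in their order, viewed as pairs of half-edges, put
\[
W(\Gamma)=\pi_{e_1}\cdots\pi_{e_N}V_\Gamma\in\Lambda .
\]
The weight of $W(\Gamma)$ is the number of hairs. The map $W$ is multiplicative for unions of diagrams along the hub.

\begin{prop}\label{prop:W}
The map $W\colon\mB\to\Lambda$ is well defined and has the following properties.
\begin{enumerate}
\item The wheel with $a$ spokes, with its center as the hub, is sent to $\pm2\,a!\,w_a$.
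\item $W(Y\Gamma)=\mY\,W(\Gamma)$.
\item $W(\Gamma*\Gamma')=(-1)^{|\Gamma|}\,\tau\bigl(DW(\Gamma)\cdot DW(\Gamma')\bigr)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:commute}, $W$ respects the sign rule for edges. In an IHX relation apply the operator of the new edge first. By \eqref{equ:fierz} this produces the sum of $\tau([c_1,c_2][c_3,c_4])=\tau(c_1[c_2,[c_3,c_4]])$ over the cyclic permutations of $2,3,4$. It vanishes by the Jacobi identity.

(1) Applying the operators of the spokes turns each rim vertex into $\pm\tau(c_i[x,c_j])$. Applying those of all rim edges but one then gives $\pm\tau(c_j\ad_x^a c_i)$. The last edge gives $\pm2\sum_r(-1)^r\binom ar p_{a-r}p_r$ by \eqref{equ:fierz}.

(2) Since $D\tau(xc_i)=c_i$, the operator $\tau D^3$ replaces three factors $\tau(xc_i)\tau(xc_j)\tau(xc_l)$ of $V_\Gamma$ by $3\tau(c_i[c_j,c_l])$, summed over all sets $\{i,j,l\}$. By Lemma \ref{lem:commute} we get $3W(Y\Gamma)=\tau D^3W(\Gamma)$. It remains to show that $\tau D^3=3\mY$ on $\Lambda$.

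Let $\partial_n=\partial/\partial p_n$. On $\Lambda[x]$ we have $D=D_1+2D_2$, where
\[
D_1=\sum_{n\geq1} nx^{n-1}\partial_n,\qquad D_2(Fx^m)=\sum_{i+j=m-1}p_iFx^j\quad(F\in\Lambda).
\]
Both square to zero, and $D_2F=0$. Hence $D^3F=2D_1D_2D_1F$, and
\[
\tau D^3F=\sum_n n(n-1)(n-2)\,p_{n-3}\,\partial_nF-2\sum_{m,n\geq1}mn\,C_{mn}\,\partial_m\partial_nF,
\qquad C_{mn}=\sum_{i=0}^{n-2}p_{m+n-3-i}\,p_i .
\]
As the $p_i$ anticommute, $C_{mn}-C_{nm}=\sum_{i=0}^{m+n-3}p_{m+n-3-i}\,p_i=0$. Since $\partial_m\partial_n$ is antisymmetric, the second sum vanishes.

(3) Let $e=\{i,i'\}$ be a hair of $\Gamma$, with $i'$ at the hub. Move $e$ to the first position and apply the operators of all other edges. The result, including the sign, has the form $\tau(c_iM_e)\tau(xc_{i'})$ with $M_e\in\Lambda[x]$. If we use the letter $x'$ instead of $x$ on this one hair, then applying $\pi_e$ gives $\tau(x'M_e)$. Since $D$ is a sum over the occurrences of $x$, it follows that $DW(\Gamma)=\sum_eM_e$. The same holds for $\Gamma'$. In the term $(e,f)$ of $\Gamma*\Gamma'$, moving $f$ past the edges of $\Gamma$ costs $(-1)^{|\Gamma|}$. So this term is sent to
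\[
(-1)^{|\Gamma|}\pi_{ij}\bigl(\tau(c_iM_e)\tau(c_jM_f)\bigr)=(-1)^{|\Gamma|}\tau(M_eM_f).\qedhere
\]
\end{proof}

We will use (3) with a wheel as the second argument. We have $D\st{\gamma,-\gamma}=\gamma e^{\gamma x}\st{-\gamma}+\gamma e^{-\gamma x}\st{\gamma}$, and the two summands have the same odd part in $\gamma$. Hence, for odd $a,b,c$,
\begin{align}
\tau\bigl(D\st{\xi_1,\dots,\xi_n}\cdot Dw_c\bigr)&=2\,[\gamma^{c-1}]\sum_{i=1}^n\xi_i\,\st{\xi_1,\dots,\xi_i+\gamma,\dots,\xi_n,-\gamma},\label{equ:pair}\\
\tau(Dw_a\cdot Dw_b)&=4\,[\alpha^{a-1}\beta^{b-1}]\,\st{\alpha+\beta,-\alpha,-\beta}.\label{equ:pair2}
\end{align}

\section{The proof of Theorems \ref{thm:main} and \ref{thm:brackets}}\label{sec:proof}
The ``only if'' parts of Theorem \ref{thm:brackets} restate the bound $k\leq g-3$. We prove the nonvanishing. After extending the ground field we may fix $\theta\in\K$ with $\theta^2=-4$.

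\subsection{A differential equation}
For $X\in\GC_2$, with component $X_k$ in degree $k$, put
\[
\widehat X=\sum_{k\geq0}(\theta t)^k\,W(JX_k)\in\Lambda[t].
\]
We write $\equiv$ for equality modulo terms of weight zero. Such terms are killed by $\mY$ and by $D$.

\begin{prop}\label{prop:ode}
Suppose that $dZ=\sum_i[X^i,X'^{\,i}]$, where $Z,X^i,X'^{\,i}\in\GC_2$ are homogeneous in the number of edges. Then
\[
(\partial_t-2t\mY)\widehat Z\equiv\theta\sum_i(-1)^{|X^i|}\,\tau\bigl(D\widehat{X^i}\cdot D\widehat{X'^{\,i}}\bigr).
\]
Moreover $\mY\widehat Z(0)=0$, and $\widehat Z(0)=0$ if $|Z|$ is odd.
\end{prop}
\begin{proof}
The component of $dZ$ in degree $k-1$ is $\nabla Z_k+\delta Z_{k-2}$. By Propositions \ref{prop:J} and \ref{prop:W}, $WJ'$ sends it to $2k\,WJZ_k+\mY\,WJZ_{k-2}$, up to terms of weight zero. The same propositions evaluate $WJ'$ on brackets. Multiply by $\frac\theta2(\theta t)^{k-1}$ and sum over $k$ to get the equation. Finally, $JZ_0$ consists of unions of wheels, so $\widehat Z(0)$ is a polynomial in the $w_a$. If $|Z|$ is odd then $Z_0=0$.
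\end{proof}

\subsection{Primitives for the deformed differential}
For each odd $a\geq3$ choose a class $\sigma_a$ with nonzero wheel coefficient, taking the given one for $a=c$. Represent it by graphs without cut vertices. Then $J\sigma_a$ is a nonzero multiple of the wheel, and we rescale so that $WJ\sigma_a=w_a$.

We extend $\sigma_a$, one loop order at a time, to a $d$-cocycle $\ts_a\in\sigma_a+\mF^{a+1}\GC_2$ with $2a$ edges. This is possible because the obstructions have $2a+1$ edges and loop order greater than $a$, so they lie in $H^{<0}(\GC_2)=0$. The added terms have negative degree, hence $\widehat{\ts_a}=w_a$. By Theorem \ref{thm:known}(4) there is $\lambda_a\in\sG$ with
\[
d\lambda_a=\ts_a,\qquad |\lambda_a|=2a-1 .
\]
Its component of loop order $1$ is $\kappa_aL_{2a-1}$ for some $\kappa_a\in\K$. We do not need to know in advance that $\kappa_a\neq0$.

\begin{lemma}\label{lem:trivalent}
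Let $p\geq2$ and $z\in\mF^p\sG$ with $dz\in\GC_2$. Then $z-dy\in\mF^p\GC_2$ for some $y\in\mF^p\sG$.
\end{lemma}
\begin{proof}
The associated graded complex of $(\mF^p\sG/\mF^p\GC_2,d)$ is acyclic by Theorem \ref{thm:known}(1), and the filtration is finite for each number of edges. So this quotient is acyclic.
\end{proof}

For odd $3\leq a<b$ the lemma provides $y_{ab}\in\mF^{b+1}\sG$ such that
\[
Z_{ab}:=[\lambda_a,\ts_b]-dy_{ab}\in\mF^{b+1}\GC_2,\qquad dZ_{ab}=[\ts_a,\ts_b].
\]
To solve the equation for $\widehat{Z_{ab}}$ we introduce
\[
\phi(A)=\sum_{m\geq0}\phi_mA^mt^{2m+1},\qquad \phi_m=\frac{2^m}{(2m+1)!!}.
\]
Then $(m+\frac12)\phi_m=\phi_{m-1}$ and $(\partial_t-2tA)\phi(A)=1$. The eigenvalue of $\mY$ on $\st{\alpha+\beta,-\alpha,-\beta}$ is $\alpha\beta(\alpha+\beta)$. So Proposition \ref{prop:ode} and \eqref{equ:pair2} give
\begin{equation}\label{equ:Zab}
\widehat{Z_{ab}}\equiv4\theta\,[\alpha^{a-1}\beta^{b-1}]\ \phi\bigl(\alpha\beta(\alpha+\beta)\bigr)\,\st{\alpha+\beta,-\alpha,-\beta}.
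\end{equation}
We put $Z_{ba}=-Z_{ab}$, so that \eqref{equ:Zab} also holds for $a>b$.

To detect elements of $\Lambda$ we use, for $M\geq0$, the linear functional $\ell_M$ defined by
\[
\ell_M\st{\xi_1,\dots,\xi_n}=\Bigl(\frac{\xi_1^2+\dots+\xi_n^2}{2}\Bigr)^{M}\prod_{i<j}(\xi_i-\xi_j).
\]
It is well defined because the right hand side is antisymmetric.

\subsection{One loop class}
\begin{proof}[Proof of Theorem \ref{thm:brackets}(1)]
Let $c=2a-1+2M$ with $M\geq0$. Let $X$ be the component of $Z_{ac}$ of loop order $c+1$. It has degree $2a-3$, and it differs from $\kappa_a[L_{2a-1},\sigma_c]$ by a $\delta$-coboundary. If $[L_{2a-1},\sigma_c]$ were exact, then $X$ would be exact in the direct summand $\GC_2$, and Proposition \ref{prop:J}(1) would give $JX=0$.

On the other hand $\theta^{2a-3}WJX$ is the coefficient of $t^{2a-3}$ in $\widehat{Z_{ac}}$. It has weight $2M+3>0$ by \eqref{equ:count}, so it is given by \eqref{equ:Zab}. Its image under $\ell_M$ is $4\theta\phi_{a-2}$ times
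\[
[\alpha\beta^{c-a+1}]\ (\alpha+\beta)^{a-2}(2\alpha+\beta)(\alpha+2\beta)(\beta-\alpha)(\alpha^2+\alpha\beta+\beta^2)^M
=2\bigl(a-2+2+\tfrac12-1+M\bigr)=c .
\]
Hence $JX\neq0$.
\end{proof}

\subsection{Two loop classes}
Now let $3\leq a<b$ be odd and $c=2a+2b-5+2M$ with $M\geq0$. Consider
\[
z=[\lambda_a,[\lambda_b,\ts_c]]-[\ts_a,y_{bc}]+[y_{ab},\ts_c]+[\ts_b,y_{ac}]\in\mF^{c+2}\sG .
\]
The last three terms lie in $\mF^{c+4}\sG$. The Jacobi identity gives
\begin{equation}\label{equ:dz}
dz=-[Z_{ab},\ts_c]-[Z_{bc},\ts_a]-[Z_{ca},\ts_b]\in\mF^{c+4}\GC_2 .
\end{equation}
Let $Z\in\GC_2$ be any element with $|Z|=|z|$ and $dZ=dz$. We compute $\widehat Z$. Cyclic sums below refer to $\alpha\to\beta\to\gamma\to\alpha$. By Proposition \ref{prop:ode}, \eqref{equ:pair} and \eqref{equ:Zab}, $(\partial_t-2t\mY)\widehat Z$ is congruent to the coefficient of $\alpha^{a-1}\beta^{b-1}\gamma^{c-1}$ in
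\[
8\theta^2\sum_{\rm cyc}\phi\bigl(\alpha\beta(\alpha+\beta)\bigr)
\Bigl((\alpha+\beta)E-\alpha E_\alpha-\beta\st{\alpha+\beta,-\alpha,\gamma-\beta,-\gamma}\Bigr),
\]
where
\begin{align*}
E&=\st{\alpha+\beta+\gamma,-\alpha,-\beta,-\gamma},& E_\alpha&=\st{\alpha+\beta,\gamma-\alpha,-\beta,-\gamma},\\
E_\beta&=\st{\beta+\gamma,\alpha-\beta,-\gamma,-\alpha},& E_\gamma&=\st{\gamma+\alpha,\beta-\gamma,-\alpha,-\beta}.
\end{align*}
The exponents $a-1,b-1,c-1$ are even. So we may replace $\beta$ by $-\beta$ in the third term, and likewise in its cyclic images. This turns it into $-\beta\,\phi(\beta\alpha(\beta-\alpha))E_\beta$. The cyclic sum becomes
\[
\sum_{\rm cyc}(\alpha+\beta)\,\phi\bigl(\alpha\beta(\alpha+\beta)\bigr)E
-\sum_{\rm cyc}\gamma\Bigl(\phi\bigl(\gamma\alpha(\gamma+\alpha)\bigr)+\phi\bigl(\gamma\beta(\gamma-\beta)\bigr)\Bigr)E_\gamma .
\]
By \eqref{equ:eigen}, the eigenvalue of $\mY$ on $E$ is $P=(\alpha+\beta)(\beta+\gamma)(\gamma+\alpha)$, and on $E_\gamma$ it is $\gamma\alpha(\gamma+\alpha)+\gamma\beta(\gamma-\beta)$. Moreover $\partial_t-2t(A+B)$ sends $\phi(A)\phi(B)$ to $\phi(A)+\phi(B)$. Since $\mY\widehat Z(0)=0$, we conclude that
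\begin{equation}\label{equ:Zabc}
\begin{gathered}
\widehat Z\equiv\widehat Z(0)+8\theta^2\,[\alpha^{a-1}\beta^{b-1}\gamma^{c-1}]\,U,\\
U=\Psi E-\sum_{\rm cyc}\gamma\,\phi\bigl(\gamma\alpha(\gamma+\alpha)\bigr)\,\phi\bigl(\gamma\beta(\gamma-\beta)\bigr)E_\gamma ,
\end{gathered}
\end{equation}
where $\Psi\in\K[\alpha,\beta,\gamma][[t]]$ is determined by
\begin{equation}\label{equ:Psi}
(\partial_t-2tP)\Psi=\sum_{\rm cyc}(\alpha+\beta)\,\phi\bigl(\alpha\beta(\alpha+\beta)\bigr),\qquad\Psi|_{t=0}=0 .
\end{equation}
The coefficient we need is computed in Appendix \ref{app:coeff}.

\begin{lemma}\label{lem:coeff}
With $a,b,c,M$ as above,
\[
[t^{2a+2b-8}\alpha^{a-1}\beta^{b-1}\gamma^{c-1}]\ \ell_M(U)=c(c+1)(b-a)\,\phi_{a-2}\,\phi_{b-2}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:brackets}(2)]
By Lemma \ref{lem:trivalent} there is $Z=z-dy\in\mF^{c+2}\GC_2$ with $y\in\mF^{c+2}\sG$. Its component of loop order $c+2$ differs from $\kappa_a\kappa_b[L_{2a-1},[L_{2b-1},\sigma_c]]$ by a $\delta$-coboundary. Suppose that the double bracket is exact. Then this component equals $\delta y'$ with $y'\in\GC_2$ of loop order $c+2$. Replacing $Z$ by $Z-dy'$, we may assume that $Z\in\mF^{c+3}\GC_2$, and we still have $dZ=dz$.

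Let $X$ be the component of $Z$ of loop order $g=c+3$. By \eqref{equ:dz} we have $\delta X=0$. The degree of $X$ is $k=2a+2b-8$, so $g-k=2M+6$ is even. Proposition \ref{prop:J}(5) gives $JX=0$. But $k>0$ and $WJX$ has weight $2M+6>0$, so $\ell_M(WJX)\neq0$ by \eqref{equ:Zabc} and Lemma \ref{lem:coeff}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $k\equiv3\pmod 4$, apply Theorem \ref{thm:brackets}(1) with $a=(k+3)/2$ and $c=g-1$. If $k\equiv2\pmod4$ and $k\geq10$, apply Theorem \ref{thm:brackets}(2) with $a=3$, $b=k/2$ and $c=g-2$. In both cases the condition on $c$ reads $g\geq k+3$.
\end{proof}

\section{Applications}\label{sec:app}
In this section $\K=\Q$.

\subsection{Moduli spaces of curves}
We use two results. First, Chan, Galatius and Payne \cite{CGP} showed that
\[
W_0H_c^{2g+k}(\mM_g)\cong H^k(\GC_2)_g ,
\]
and deduced from \cite{W,Br1} that for $k=0$ the dimension is at least $1.3^g$ for all large $g$. Second, let $V^n_g$ be the part of degree $n$ and total genus $g$ of the graded symmetric power $\Sym^{10}\bigl(\bigoplus_{h\geq3}W_0H_c^\bullet(\mM_h)\bigr)$. By \cite[Theorem 1.1]{PW} there is an injection
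\begin{equation}\label{equ:PW}
V^{n-21}_{g-1}\otimes H^{11}(\overline{\mM}_{1,11})\hookrightarrow \mathrm{gr}_{11}H_c^n(\mM_g),
\end{equation}
and $H^{11}(\overline{\mM}_{1,11})$ has dimension $2$. The deduction below follows that of \cite[Corollary 1.2]{PW}.

\begin{proof}[Proof of Corollary \ref{cor:Mg}]
The cases $k<28$ are contained in \cite[Corollary 1.2]{PW}. For $k\geq28$ we can write $k-19=k_1+\dots+k_r$ with $r\leq4$ and positive integers $k_i\equiv3\pmod4$. By Theorem \ref{thm:main} there are nonzero classes $X_i\in H^{k_i}(\GC_2)$ of pairwise distinct loop orders. The map
\[
\psi\mapsto X_1\cdots X_r\,\sigma_3^{\,9-r}\,\psi
\]
from $H^0(\GC_2)$ to the tenth symmetric power is injective, since the $X_i$ are linearly independent odd elements and $H^0(\GC_2)$ is even. For a constant $g_0$ it sends $H^0(\GC_2)_{g-g_0}$ to genus $g-1$ and degree $2(g-1)+k-19=2g+k-21$. By \eqref{equ:PW},
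\[
\dim H_c^{2g+k}(\mM_g)\geq2\dim H^0(\GC_2)_{g-g_0}.\qedhere
\]
\end{proof}

\subsection{Diffeomorphisms of disks}
The space of connected trivalent graphs with $2m$ vertices, modulo IHX relations, is $H^{m-2}(\GC_2)_{m+1}$. T. Watanabe \cite{Wat1,Wat2} showed that, for even $n\geq4$, its dimension is a lower bound for that of $\pi_{m(n-3)}\bigl(B\mathrm{Diff}_\partial(D^n)\bigr)\otimes\Q$. The case $g=k+3$ of Theorem \ref{thm:main} therefore gives the following.

\begin{cor}\label{cor:disks}
Let $n\geq4$ be even, and let $m\geq9$ be congruent to $0$ or $1$ modulo $4$. Then
\[
\pi_{m(n-3)}\bigl(B\mathrm{Diff}_\partial(D^n)\bigr)\otimes\Q\neq0 .
\]
In particular $B\mathrm{Diff}_\partial(D^4)$ has nonzero rational homotopy groups in infinitely many degrees.
\end{cor}

\appendix
\section{The matrix model and the proof of Lemma \ref{lem:commute}}\label{app:matrix}
Fix $n$. For each letter $u$ take $n\times n$ matrices $u_0,u_1$ of free supercommuting variables, of parities $|u|$ and $|u|+1$. Let $R$ be the algebra generated by all these variables. Adjoin to $\mathrm{Mat}_n(R)$ an odd element $\eta$ with $\eta^2=1$ that supercommutes with it. Put $\tau(A_0+\eta A_1)=\tr A_1$. This map is right $R$-linear and satisfies $\tau(AB)=(-1)^{|A||B|}\tau(BA)$. So the substitution $u=u_0+\eta u_1$ defines an evaluation of $\mT\otimes\mA$.

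Let $\partial_{u_i}$ be the matrix whose $(r,s)$ entry is $\partial/\partial(u_i)_{sr}$, and put
\[
\tilde D_u=\partial_{u_1}+(-1)^{|u|}\eta\,\partial_{u_0}.
\]
Let $A=A_0+\eta A_1$ and $B=B_0+\eta B_1$ be homogeneous and independent of $u$. Then $\tau(uB)=\tr(u_1B_0)+(-1)^{|u|}\tr(u_0B_1)$, so $\tilde D_u\tau(uB)=B$. Furthermore
\begin{align*}
\partial_{u_1}(Au)&=(-1)^{(|A|+1)|u|}\,(\tr A_1-\eta\tr A_0),\\
(-1)^{|u|}\eta\,\partial_{u_0}(Au)&=(-1)^{(|A|+1)|u|}\,(\tr A_1+\eta\tr A_0),
\end{align*}
so $\tilde D_u(AuB)=2(-1)^{(|A|+1)|u|}\tau(A)B$. By the Leibniz rule and \eqref{equ:D}, the evaluation intertwines $D_u$ and $\tilde D_u$. Thus $\pi_{ij}$ and $\tau D_x^3$ become the constant coefficient differential operators $\tau(\tilde D_{c_i}\tilde D_{c_j})$ and $\tau(\tilde D_x^3)$ on $R$. The first is odd and symmetric in $i,j$, and the second is even. Constant coefficient operators supercommute. So the identities of the lemma hold after evaluation, for every $n$.

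The evaluation kills $\tau(1)$. However, a nonzero $F\in\mT$ that involves only nonempty words has a nonzero evaluation for some $n$. This belongs to the invariant theory of $Q(n)$ \cite{Ser}, and we recall the argument. By polarization we may assume that $F$ is multilinear in letters $u^1,\dots,u^n$. Its monomials then correspond to permutations, with one trace for each cycle. Given a permutation $\rho$, set all entries of $u^i_0$ and $u^i_1$ to zero except those in position $(i,\rho(i))$. The monomial of $\rho$ remains nonzero and all others vanish.

Finally let $F\in\mT$ be an arbitrary monomial. Choose a new even letter $z$. Let $F^z$ be obtained by inserting $z$ after each letter and replacing $\tau(1)$ by $\tau(z)$. Apply a composite of the operators in the lemma to $F^z$. By induction using \eqref{equ:D}, every letter other than $z$ has a $z$ on both sides at each stage, and no empty trace is created. Hence the identities hold on $F^z$. Setting $z=1$ commutes with the operators, so they hold on $F$. \qed

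\section{Proof of Lemma \ref{lem:coeff}}\label{app:coeff}
The coefficient of $t^{2a+2b-8}$ in $\ell_M(U)$ is homogeneous in $\alpha,\beta,\gamma$, of degree
\[
1+3(a+b-5)+6+2M=a+b+c-3 .
\]
So we may set $\gamma=1$. Say that $\alpha^i\beta^jt^n$ has \emph{order} $i+j-n/2$, and write $O(r)$ for a series all of whose terms have order at least $r$. The monomial $t^{2a+2b-8}\alpha^{a-1}\beta^{b-1}$ has order $2$. Note that $\phi(A)=O(-\frac12)$ if $A$ has no constant term. Put $s=\alpha+\beta$.

\subsection*{The terms with $E_\alpha$ and $E_\beta$}
At $\beta=0$ the polynomial $\ell_M(E_\beta)=\ell_M\st{1,\alpha,-1,-\alpha}$ is odd in $\alpha$. So $\ell_M(E_\beta)$ contains neither the monomial $1$ nor $\alpha^2$. The corresponding term of $\ell_M(U)$ is therefore
\[
-t\beta\,\phi(\beta+\beta^2)\,\ell_M(E_\beta)+O(3),
\]
and its part of order $2$ has degree at most $1$ in $\alpha$. As $a-1\geq2$, it does not contribute. The same argument, with the roles of $\alpha$ and $\beta$ exchanged, disposes of $E_\alpha$.

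\subsection*{The series $\Psi$}
Put $A=\alpha+\alpha^2$, $B=\beta+\beta^2$, $u=\phi(A)$, $v=\phi(B)$ and $\rho=(1+\alpha)^{-1}(1+\beta)^{-1}$. Primes denote derivatives in $t$. We claim that
\begin{equation}\label{equ:Psi0}
\Psi=\Psi_0+O(2),\qquad \Psi_0=uv+\frac\rho2(u'v'-1)+\frac18u''v''.
\end{equation}
Let $\mL=\partial_t-2t(A+B)$. From $u'=1+2tAu$ and $v'=1+2tBv$ we get
\begin{align*}
\mL(uv)&=u+v,\\
\mL(u'v'-1)&=2Au+2Bv+8tABuv+2t(A+B),\\
\mL(u''v'')&=8AB\bigl(u+v+2t(A+B)uv+2tu'v'\bigr).
\end{align*}
We have $\rho AB=\alpha\beta$, $\rho A=\alpha-\alpha\beta+O(3)$, $\rho B=\beta-\alpha\beta+O(3)$ and $P-A-B=\alpha\beta(2+s)$. Hence
\begin{align*}
\mL\Psi_0&=(1+\alpha)u+(1+\beta)v+st+2t\alpha\beta\bigl((2+s)uv+u'v'-1\bigr)+O(\tfrac52)\\
&=(1+\alpha)u+(1+\beta)v+s\,\phi(\alpha\beta s)+2t(P-A-B)\Psi_0+O(\tfrac52).
\end{align*}
So $\Psi_0$ satisfies the equation in \eqref{equ:Psi} up to $O(\frac52)$, and it vanishes at $t=0$. Since $P=O(1)$, induction on the power of $t$ gives \eqref{equ:Psi0}.

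\subsection*{The terms with $E$ and $E_\gamma$}
These two series equal $\st{\frac s2+r,\frac s2-r,-\alpha,-\beta}$ for $r=r_+$ and $r=r_-$ respectively, where $r_\pm=1+\frac12(\alpha\pm\beta)$. The value of $\ell_M$ is
\[
2r(\beta-\alpha)\Bigl(r^2-(\tfrac s2+\alpha)^2\Bigr)\Bigl(r^2-(\tfrac s2+\beta)^2\Bigr)\Bigl(r^2+\tfrac{s^2}4+\tfrac{\alpha^2+\beta^2}2\Bigr)^M
=2(\beta-\alpha)\,r^{2N}\bigl(1+Q+O(3)\bigr).
\]
Here $N=M+\frac52$, and $Q$ is a quadratic form in $\alpha,\beta$ that is the same for $r_+$ and $r_-$. Put
\[
\Omega=\Psi_0\,r_+^{2N}-\phi(\alpha+\alpha^2)\,\phi(\beta-\beta^2)\,r_-^{2N}.
\]
The terms of order $-1$ cancel in $\Omega$, so $Q$ does not contribute. The two terms of $\ell_M(U)$ thus add up to $2(\beta-\alpha)\Omega+O(3)$.

Expanding the definitions, the part of $\Omega$ of order $1$ is, apart from terms independent of $t$,
\begin{multline*}
2\sum_{m,n\geq0}\phi_m\phi_n\,\alpha^m\beta^nt^{2m+2n}\Bigl(\bigl((m+N)(n+N)-\tfrac N2\bigr)\alpha\beta t^2\\
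+(m+\tfrac12)(n+\tfrac12)\bigl((m-1+N)\alpha+(n-1+N)\beta+mn\,t^{-2}\bigr)\Bigr).
\end{multline*}
Using $(m+\frac12)\phi_m=\phi_{m-1}$, the coefficient of $\alpha^{i+1}\beta^{j+1}t^{2i+2j+2}$ for $i,j\geq0$ is
\begin{multline*}
2\phi_i\phi_j\Bigl((i+N)(j+N)-\tfrac N2+(i+\tfrac12)(i-1+N)+(j+\tfrac12)(j-1+N)+(i+1)(j+1)\Bigr)\\
=\phi_i\phi_j\,(i+j+N)(2i+2j+2N+1).
\end{multline*}
We need $(i,j)=(a-2,b-3)$ and $(i,j)=(a-3,b-2)$. In both cases $i+j+N=c/2$. So the coefficient in the lemma is
\[
c(c+1)\,(\phi_{a-2}\phi_{b-3}-\phi_{a-3}\phi_{b-2})=c(c+1)(b-a)\,\phi_{a-2}\phi_{b-2},
\]
as claimed. \qed

\end{document}
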